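\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\End}{End}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\oC}{\overline{C}}
\newcommand{\ok}{\overline{\kappa}}
\newcommand{\la}{\lambda}

\title{Positive bases, harmonic polynomials,\\ and an $\mathbf{a}$-function for $p$-cells}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $W$ be a finite Coxeter group. We prove that, for $x$ and $y$ in the
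fundamental chamber, the element $\sum_{w}e^{(x,wy)}w$ lies in the closed
cone spanned by the products of the elements $1+s$, where $s$ is a simple
reflection. From this we obtain an analogue of Lusztig's $\ba$-function
and analogues of Joseph's Goldie rank polynomials for every positive basis
of the group algebra. In particular we get them for the $p$-canonical basis,
with no restriction on $p$. The function is strictly monotone on two-sided
cells, and the polynomials classify the left cells. Every left cell module
has a unique constituent of minimal $b$-invariant, which is its
Perron-Frobenius constituent. As an application we embed the set of two-sided
Kazhdan-Lusztig cells into the set of two-sided $p$-cells.
\end{abstract}

\tableofcontents

\section{Introduction}\label{s1}

This paper is about cells for bases of the group algebra of a finite Coxeter
group which have non-negative structure constants. For the Kazhdan-Lusztig
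basis of a Weyl group (\cite{KL}) two invariants govern the theory. Lusztig's
$\ba$-function is constant on two-sided cells and strictly monotone along
their partial order (\cite{Lu2}). Joseph's Goldie rank polynomials
distinguish the left cells and form bases of the special representations
(\cite{Jo}).

In modular representation theory the Kazhdan-Lusztig basis is replaced by the
$p$-canonical basis (\cite{JW}), whose cells were studied by Jensen
(\cite{Je1,Je2}). Here neither construction carries over directly. The usual
arguments for the $\ba$-function need degree bounds on Kazhdan-Lusztig
polynomials, which fail for the $p$-canonical basis. Joseph's arguments
need the enveloping algebra. Another natural candidate is the eigenvalue of
the full twist, which is the subject of the conjectures in \cite{EJG}.
However, it does not separate comparable $p$-cells, as the second example
below shows. The problem we address is to find both invariants for $p$-cells.
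We solve it for every \emph{positive basis} (Definition~\ref{dbasis}).

Let $W$ be a finite reflection group on a Euclidean space $V$, with simple
reflections $S$ and open fundamental chamber $C$. Given a positive basis $\B$
of $\R[W]$, write
\begin{equation}\label{ekernel}
K(x,y)=\sum_{w\in W}e^{(x,wy)}\,w=\sum_{c\in\B}\kappa_c(x,y)\,c,
\qquad x,y\in V.
\end{equation}
Let $\bb(c)$ be the order of vanishing of $\kappa_c$ along $x=0$, and let
$\ok_c$ be the leading term. We prove the following:
\begin{itemize}
\item for $x,y\in C$ the element $K(x,y)$ lies in the closed cone spanned by
the products of the elements $1+s$, $s\in S$ (Theorem~\ref{tpos});
\item every cell of a module on which all $1+s$ act by non-negative matrices
has exactly one constituent of minimal $b$-invariant, and this constituent
occurs once (Theorem~\ref{tcell});
\item the function $\bb$ is constant on two-sided cells and strictly monotone
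along their order (Theorem~\ref{tmain});
\item the leading term $\ok_c$ is a product of two harmonic polynomials,
positive on $C$, which determine the right and the left cell of $c$
(Theorem~\ref{tjoseph});
\item every special representation for the Kazhdan-Lusztig basis is special
for the $p$-canonical basis (Corollary~\ref{cp}).
\end{itemize}
For the Kazhdan-Lusztig basis of a Weyl group, $\bb$ is the function
$w\mapsto\ba(w_0w)$, where $w_0$ is the longest element. We first look at two
examples.

\subsection*{An example in rank one}

Let $W=\{1,s\}$ act on $V=\R$, and let $\B=\{1,1+s\}$. Then
\[
K(x,y)=2\sinh(xy)\cdot 1+e^{-xy}\cdot(1+s).
\]
Both coefficients are positive for $x,y>0$. They vanish to orders $1$ and $0$.
These are the lowest degrees in which the two cell modules, the sign module
and the trivial module, occur in $\R[x]$.

\subsection*{An example in characteristic two}

Let $W$ be of type $B_2$, with $s(x_1,x_2)=(x_2,x_1)$ and
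$t(x_1,x_2)=(x_1,-x_2)$, and let $C$ be given by $x_1>x_2>0$. The
Kazhdan-Lusztig basis consists of the elements $c_w=\sum_{z\leq w}z$.
For the appropriate choice of root lengths, the $2$-canonical basis is obtained
by replacing $c_{sts}$ with $c_{sts}+c_s$ (see \cite{JW}). For this basis one
computes
\[
\kappa_{s}=4\sinh(x_1y_2)\sinh(x_2y_1),\qquad
\kappa_{sts}=2e^{-x_1y_1}\sinh(x_2y_2).
\]
The coefficient of $c_s$ in the Kazhdan-Lusztig basis is the sum of these
two functions, and has order $1$. In characteristic two the order rises
to $2$, and $s$ becomes a cell by itself:
\begin{center}
\begin{tabular}{|l|c|c|c|c|}
\hline
Two-sided $2$-cell & $\{1\}$ & $\{s\}$ & $\{t,st,ts,sts,tst\}$ & $\{w_0\}$\\
\hline
Value of $\bb$ & $4$ & $2$ & $1$ & $0$\\
\hline
Eigenvalue of $T_{w_0}^2$ & $1$ & $q^4$ & $q^4$ & $q^8$\\
\hline
\end{tabular}
\end{center}
The last row refers to the Hecke algebra with relations $(T_s-q)(T_s+1)=0$.

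\subsection*{Earlier work}

For the Kazhdan-Lusztig basis of a Weyl group, the conclusions of
Theorems~\ref{tmain} and~\ref{tjoseph} belong to the work of Joseph and Lusztig
(\cite{Jo,Lu1,Lu2}). The idea of taking the leading term of a sum of
exponentials is Joseph's. Kildetoft and Mazorchuk (\cite{KM}) used the
Perron-Frobenius theorem to attach a \emph{special module} to a cell of any
positively based algebra; see \cite{Lu3} for Weyl groups and \cite{Je2} for
$p$-cells. Several facts which we obtain along the way are due to them: the
special module occurs once in a left cell and depends only on the two-sided
cell, and left cells in one two-sided cell are incomparable. What we add is
the description of the special module by polynomials, and the monotone
function which comes with it.

For symmetric groups, Theorem~\ref{tpos} follows from the total positivity of
the matrix $(e^{x_iy_j})$ and the work of Stembridge (\cite{St1}), see also
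\cite{RS}. For general $W$ the positivity of its image under the sign
character is an instance of the reflection principle (\cite{KMc,GZ}); it was
studied in \cite{GR}. Our proof adapts the maximum principle for invariant
convex sets of parabolic systems (\cite{We}).

\subsection*{What is not proved}

All our results concern Grothendieck groups at $q=1$. We do not prove the
conjectures of \cite{EJG} on the half twist. We also do not construct an
asymptotic ring for $p$-cells. Of Lusztig's properties P1--P15
(\cite[Chapter~14]{Lu2}) we obtain the analogues of P4, P9, P10 and P11, which
relate the $\ba$-function to the cell preorders.

\section{Preliminaries}\label{s2}

Throughout, $A=\R[W]$ and $\theta_s=1+s$ for $s\in S$. A \emph{module} is a
finite-dimensional left $A$-module. We use the following standard facts (see
\cite[1.12]{Hu}). The closure $\oC$ meets each $W$-orbit in exactly one point.
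The stabilizer of $x\in\oC$ is a standard parabolic subgroup $W_I$, and
$W_I\oC$ is a neighbourhood of $x$. We denote by $\Delta$ the Laplace operator
and by $\gamma$ the standard Gaussian probability measure on $V$.

\subsection{Covariants and the exponential kernel}

For a module $M$ let $\Cov_n(M)$ be the space of $W$-equivariant polynomial
maps $V\to M$ which are homogeneous of degree $n$. For $M\neq0$ the
\emph{$b$-invariant} $b(M)$ is the least $n$ with $\Cov_n(M)\neq0$. It exists,
since every simple module occurs in the polynomial ring $\R[V]$. Real modules
are self-dual, so $b(M)$ is the lowest degree in which some constituent of
$M$ occurs in $\R[V]$.

The kernel \eqref{ekernel} is the sum of its homogeneous parts
\[
K_n(x,y)=\frac1{n!}\sum_{w\in W}(x,wy)^n\,w .
\]
For $u\in W$ we have
\begin{equation}\label{eequiv}
K_n(ux,y)=uK_n(x,y),\qquad K_n(x,uy)=K_n(x,y)u^{-1}.
\end{equation}
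For matrices $k,k'$ of polynomials on $V\times V$ we define an associative
product by
\[
(k*k')(x,z)=\int_Ck(x,y)\,k'(y,z)\,d\gamma(y).
\]

\begin{lemma}\label{lrep}
Let $M\neq0$ be a module and $b=b(M)$. Let $k(x,y)$ be the operator by which
$K_b(x,y)$ acts on $M$.
\begin{enumerate}[(i)]
\item\label{lrep.1} For $n<b$ the element $K_n(x,y)$ acts on $M$ as zero.
\item\label{lrep.2} Every $P\in\Cov_b(M)$ is harmonic and satisfies
\[
P(x)=\int_Ck(x,y)P(y)\,d\gamma(y).
\]
\item\label{lrep.3} We have $k\neq0$ and $k*k=k$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eequiv}, the map $x\mapsto K_n(x,y)m$ belongs to $\Cov_n(M)$ for all
$y\in V$ and $m\in M$. This gives \eqref{lrep.1}.

If $P\in\Cov_b(M)$, then $\Delta P\in\Cov_{b-2}(M)=0$. Completing the square
and using the mean value property of harmonic functions, we get
\[
\int_Ve^{(x,y)}P(y)\,d\gamma(y)=e^{|x|^2/2}P(x).
\]
Take the part of degree $b$ in $x$ and cut $V$ into chambers. The result is
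\[
P(x)=\frac1{b!}\sum_{w\in W}\int_C(x,wy)^bP(wy)\,d\gamma(y)
=\int_Ck(x,y)P(y)\,d\gamma(y).
\]
This proves \eqref{lrep.2}, and also that $k\neq0$. To get $k*k=k$, apply
\eqref{lrep.2} to the covariants $x\mapsto k(x,z)m$.
\end{proof}

\subsection{Positive modules and positive bases}

\begin{definition}\label{dmodule}\rm
A \emph{positive module} is a module $M$ with a basis $(m_i)$ in which all
$\theta_s$, $s\in S$, have matrices with non-negative entries.
\end{definition}

Let $\preceq$ be the preorder on the indices generated by the relations
$i\preceq j$ whenever $(\theta_s)_{ij}>0$ for some $s$. Its equivalence classes
are the \emph{cells} of $M$. A set of basis vectors which is closed downwards
spans a submodule. Hence each cell $\Gamma$ gives a subquotient $M_\Gamma$, the
\emph{cell module}, on which an element of $A$ acts by the
$\Gamma\times\Gamma$ block of its matrix. We call $M$ \emph{transitive} if it
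has exactly one cell. Cell modules are transitive.

\begin{definition}\label{dbasis}\rm
A basis $\B$ of $A$ is \emph{positive} if the following conditions hold:
\begin{enumerate}[(B1)]
\item the structure constants of $\B$ are non-negative;
\item the elements $1$ and $\theta_s$, $s\in S$, are non-negative linear
combinations of elements of $\B$;
\item each element of $\B$ occurs with a non-zero coefficient in some product
$\theta_{s_1}\cdots\theta_{s_r}$, $r\geq0$.
\end{enumerate}
\end{definition}

A positive basis makes $A$ a positive module. We denote the resulting preorder
on $\B$ by $\leq_L$, and call its classes \emph{left cells}. By (B1)--(B3), if
$c$ occurs in $dc'$ for some $d\in\B$, then $c\leq_Lc'$. Right multiplication
defines $\leq_R$ and the \emph{right cells}. These two preorders generate a
preorder $\leq$, whose classes are the \emph{two-sided cells}.

Let $*$ in the exponent denote the anti-automorphism $w\mapsto w^{-1}$ of $A$.
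Then $\B^*$ is again a positive basis, and $K(x,y)^*=K(y,x)$. So each statement
about left cells has a counterpart for right cells, with $x$ and $y$
interchanged.

\section{Positivity of the exponential kernel}\label{s3}

In this section we prove the positivity theorem on which the rest depends.
Let $\cP\subset A$ be the closure of the convex cone spanned by all products
$\theta_{s_1}\cdots\theta_{s_r}$, $r\geq0$. Let $\cP_1$ be the set of elements
of $\cP$ on which the trivial character takes the value $1$. Elements of $\cP$
have non-negative coefficients in the basis $W$. Hence $\cP_1$ is compact. It
contains $1$ and is closed under multiplication.

\begin{lemma}\label{lidem}
For $I\subset S$ the idempotent $e_I=|W_I|^{-1}\sum_{w\in W_I}w$ belongs to
$\cP_1$.
\end{lemma}

\begin{proof}
Give $A$ the inner product for which $W$ is an orthonormal basis. Left
multiplication by $\theta_s/2$ is an orthogonal projection. For $s\in I$ it
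fixes $e_IA$ pointwise and preserves $(1-e_I)A$. Let $a\in\cP_1$ be the product
of the $\theta_s/2$, $s\in I$, in some order. If $|av|=|v|$, then each of these
projections fixes $v$, so $v\in e_IA$. Therefore $a$ has norm less than $1$ on
$(1-e_I)A$, and $a^n$ converges to $e_I$.
\end{proof}

\begin{theorem}[Positivity]\label{tpos}
For all $x,y\in\oC$ we have $K(x,y)\in\cP$.
\end{theorem}

\begin{proof}
Let $g_t(z)=(4\pi t)^{-\dim V/2}e^{-|z|^2/4t}$ be the heat kernel. Let
$f\geq0$ be a smooth function with compact support in $C$. Define
$F:[0,1]\times V\to A$ by
\[
F(t,x)=\sum_{w\in W}\Big(\int_Cg_t(x-wy)f(y)\,dy\Big)w\quad(t>0),
\qquad F(0,x)=\sum_{w\in W}f(w^{-1}x)\,w.
\]
This function is continuous. It satisfies $\partial_tF=\Delta F$ for $t>0$,
and tends to zero as $|x|\to\infty$, uniformly in $t$. Moreover,
$F(t,ux)=uF(t,x)$ for $u\in W$, and $F(0,x)=f(x)\cdot1$ for $x\in\oC$.

We claim that $F(t,x)\in\cP$ for $x\in\oC$. Let $\varphi$ be a linear form on
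$A$ which is non-negative on $\cP$. For $\delta>0$ consider the function
\[
m(a,t,x)=\varphi\big(aF(t,x)\big)+\delta t
\qquad\text{on }\ \cP_1\times[0,1]\times\oC .
\]
Assume that $m$ takes a negative value. Since $\cP_1$ is compact and $F$
vanishes at infinity, $m$ attains its minimum at some point $(a_0,t_0,x_0)$.
We have $m(a,0,x)=f(x)\varphi(a)\geq0$, so $t_0>0$.

Let $W_I$ be the stabilizer of $x_0$. Then $F(t_0,x_0)=e_IF(t_0,x_0)$. By
Lemma~\ref{lidem} we have $a_0e_I\in\cP_1$, so the minimum is also attained at
$(a_0e_I,t_0,x_0)$. The function
\[
v(t,x)=\varphi\big(a_0e_IF(t,x)\big)+\delta t
\]
is defined for all $x\in V$ and is $W_I$-invariant in $x$. Hence
$v(t,x)\geq v(t_0,x_0)$ for all $t\in[0,1]$ and all $x$ in the neighbourhood
$W_I\oC$ of $x_0$. It follows that $\Delta v\geq0$ and $\partial_tv\leq0$ at
$(t_0,x_0)$. This contradicts the equality $\partial_tv-\Delta v=\delta$.

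Thus $m\geq0$. Taking $a=1$ and letting $\delta\to0$, we get
$\varphi(F(t,x))\geq0$. A closed convex cone is the intersection of the
half-spaces containing it, so the claim follows.

Now let $f$ converge to the point mass at $y\in C$, and put $t=1/2$. We obtain
that $\cP$ contains
\[
\sum_{w\in W}e^{-|x-wy|^2/2}\,w=e^{-(|x|^2+|y|^2)/2}K(x,y).
\]
The case $y\in\oC$ follows by continuity.
\end{proof}

\begin{remark}\rm
No smaller closed convex cone which is stable under multiplication has this
property. Indeed, let $y\in C$ and let $x\in\oC$ have stabilizer $W_I$. Then
$(x,wy)<(x,y)$ for $w\notin W_I$. So $e^{-t(x,y)}K(tx,y)$ converges to
$\sum_{w\in W_I}w$ as $t\to\infty$. Such a cone must therefore contain $1$ and
all $\theta_s$.
\end{remark}

\section{Cells of positive modules}\label{s4}

In this section $M\neq0$ is a positive module, $b=b(M)$, and $k=(k_{ij})$ is
the matrix of $K_b(x,y)$ on $M$. The notation $k_{ij}\neq0$ means that $k_{ij}$
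is not the zero polynomial. We will often use that a non-zero polynomial
vanishes only on a set of measure zero.

\subsection{The leading term}

\begin{lemma}\label{lsupp}
\begin{enumerate}[(i)]
\item\label{lsupp.1} All $k_{ij}$ are non-negative on $\oC\times\oC$.
\item\label{lsupp.2} If $k_{ij}\neq0$, $i'\preceq i$ and $j\preceq j'$, then
$k_{i'j'}\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Elements of $\cP$ act on $M$ by non-negative matrices. By
Lemma~\ref{lrep}\eqref{lrep.1}, $k(x,y)$ is the limit of the matrices of
$t^{-b}K(tx,y)$ as $t\to0^+$. So \eqref{lsupp.1} follows from
Theorem~\ref{tpos}.

Assume that $k_{ij}\neq0$ and $(\theta_s)_{i'i}>0$. By \eqref{eequiv} and
\eqref{lsupp.1}, on $C\times C$ we have
\[
k_{i'j}(x,y)+k_{i'j}(sx,y)=\big(\theta_sk(x,y)\big)_{i'j}
\geq(\theta_s)_{i'i}\,k_{ij}(x,y).
\]
The right hand side is positive somewhere, hence $k_{i'j}\neq0$. In the same
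way the equality $k(x,y)+k(x,sy)=k(x,y)\theta_s$ shows that
$(\theta_s)_{jj'}>0$ implies $k_{ij'}\neq0$. The claim \eqref{lsupp.2} follows
by iterating these two steps.
\end{proof}

\subsection{The special constituent}

\begin{theorem}\label{tcell}
Assume that $M$ is transitive.
\begin{enumerate}[(i)]
\item\label{tcell.1} The space $\Cov_b(M)$ is one-dimensional. It is spanned
by a covariant $P$ whose coordinates are harmonic and strictly positive on $C$.
\item\label{tcell.2} The module $M$ has exactly one simple constituent $E$
with $b(E)=b$. It occurs once in $M$, it is spanned by the values of $P$, and
$\End_A(E)=\R$.
\item\label{tcell.3} If $a\in A$ acts on $M$ by a matrix with strictly
positive entries, then the Perron-Frobenius eigenvector of $a$ lies in $E$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemmas~\ref{lrep} and~\ref{lsupp}, all $k_{ij}$ are non-zero and
non-negative on $C\times C$. Call $z\in C$ \emph{general} if none of the
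polynomials $k_{ij}(z,-)$ is zero. Almost every $z\in C$ is general. Fix a
general $z$ and an index $j$, and put $r_i(x)=k_{ji}(z,x)$. The $r_i$ are
positive almost everywhere on $C$, and $k*k=k$ gives
\begin{equation}\label{eleft}
\sum_i\int_Cr_i(x)\,k_{il}(x,y)\,d\gamma(x)=r_l(y).
\end{equation}

Let $P\in\Cov_b(M)$ have coordinates $P_i$. By Lemma~\ref{lrep}\eqref{lrep.2},
for $x\in C$ we have
\begin{equation}\label{etriangle}
|P_i(x)|=\Big|\sum_l\int_Ck_{il}(x,y)P_l(y)\,d\gamma(y)\Big|
\leq\sum_l\int_Ck_{il}(x,y)\,|P_l(y)|\,d\gamma(y).
\end{equation}
Multiply by $r_i(x)$, integrate over $C$ and sum over $i$. By \eqref{eleft},
both sides give the same number. Hence \eqref{etriangle} is an equality for
almost every $x$, and in particular for some general $x$. For this $x$ all
weights $k_{il}(x,-)$ are positive almost everywhere. Therefore either all
$P_l$ are non-negative on $C$, or all are non-positive on $C$.

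It follows that the linear form $P\mapsto\sum_l\int_CP_l\,d\gamma$ is injective
on $\Cov_b(M)$. So this space is one-dimensional. As a generator we can take
a column $P_i(x)=k_{ij}(x,y)$, where $y\in C$ is chosen so that no $P_i$ is
zero. Each $P_i$ is then a non-zero harmonic polynomial which is non-negative
on the open set $C$. By the mean value property it has no zeros in $C$. This
proves \eqref{tcell.1}.

Write $M$ as a direct sum of simple modules. The functor $\Cov_b$ is additive,
so exactly one summand $E$ has $\Cov_b(E)\neq0$, and $P$ takes its values in
$E$. These values span a non-zero submodule, hence they span $E$. The division
algebra $\End_A(E)$ acts on the one-dimensional real space $\Cov_b(E)$, so it
equals $\R$. This proves \eqref{tcell.2}.

Finally, for $x\in C$ the vector $P(x)\in E$ has positive coordinates. By the
Perron-Frobenius theorem, suitable multiples of $a^nP(x)\in E$ converge to the
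Perron-Frobenius eigenvector of $a$. This proves \eqref{tcell.3}.
\end{proof}

We call $E$ the \emph{special constituent} of $M$. By
Theorem~\ref{tcell}\eqref{tcell.3}, for a left cell of a positive basis it is
the special module of \cite{KM}.

\subsection{Comparable cells}

We now drop the assumption that $M$ is transitive. Note that $b$ is the
minimum of the numbers $b(M_\Gamma)$ over all cells $\Gamma$.

\begin{proposition}\label{pincomp}
Let $\Gamma\neq\Gamma'$ be cells of $M$ with $b(M_\Gamma)=b(M_{\Gamma'})=b$.
Then $\Gamma$ and $\Gamma'$ are incomparable.
\end{proposition}

\begin{proof}
Assume that $\Gamma\preceq\Gamma'$. Let $e$, $e'$ and $h$ be the blocks of $k$
in positions $\Gamma\times\Gamma$, $\Gamma'\times\Gamma'$ and
$\Gamma\times\Gamma'$. Applying Lemmas~\ref{lrep} and~\ref{lsupp} to the two
cell modules, we see that $e*e=e$, $e'*e'=e'$, and that all entries of $e$ and
$e'$ are non-zero. By Lemma~\ref{lsupp}\eqref{lsupp.2} for $M$, all entries of
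$h$ are non-zero as well. Hence the entries of $X=e*h*e'$ are positive almost
everywhere on $C\times C$.

On the other hand, $k=k*k$ and all entries of $k$ are non-negative on
$C\times C$. Keeping only two of the terms in the $\Gamma\times\Gamma'$ block
of $k*k$, we get the entrywise inequality
\[
h\geq e*h+h*e'\qquad\text{on }C\times C.
\]
Multiply it by $e$ on the left and by $e'$ on the right. The result is
$X\geq2X$, a contradiction.
\end{proof}

\begin{remark}\rm
For a general positive module, $b$ need not increase along $\preceq$. Let
$W=\{1,s\}$, and let $\theta_sm_1=0$ and $\theta_sm_2=m_1+2m_2$. Then
$1\preceq2$, while the two cells have $b$-invariants $1$ and $0$. In the next
section the direction comes from the multiplication in $A$.
\end{remark}

\section{The invariants of a positive basis}\label{s5}

Fix a positive basis $\B$. Let $\kappa_{c,n}(x,y)$ be the coefficient of
$c\in\B$ in $K_n(x,y)$. The functions $e^{(x,wy)}$, $w\in W$, are linearly
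independent, so no $\kappa_c$ is zero. We can therefore define
\[
\bb(c)=\min\{n\mid\kappa_{c,n}\neq0\},\qquad \ok_c=\kappa_{c,\bb(c)}.
\]
By (B1) and (B2), the cone $\cP$ is contained in the cone spanned by $\B$.
Hence Theorem~\ref{tpos} shows that $\kappa_c$, and with it $\ok_c$, is
non-negative on $\oC\times\oC$.

For a two-sided cell $\la$, the elements $c\in\B$ with $c\not\geq\la$ span a
two-sided ideal of $A$. We denote the quotient by $A_\la$. It is a positive
module with basis $\{c\mid c\geq\la\}$, and its cells are left cells of $\B$.
The span $I_\la$ of $\la$ is a two-sided ideal of $A_\la$. Since $A_\la$ is
semisimple, $I_\la$ has an identity element.

\subsection{Monotonicity}

\begin{theorem}[The $\ba$-function]\label{tmain}
Let $c,c'\in\B$.
\begin{enumerate}[(i)]
\item\label{tmain.1} The function $\bb$ is constant on two-sided cells. If
$\Gamma$ is the left cell of $c$, then $\bb(c)=b(M_\Gamma)$.
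\item\label{tmain.2} If $c\leq c'$ and $c,c'$ lie in different two-sided
cells, then $\bb(c)<\bb(c')$.
\item\label{tmain.3} If $c\leq_Lc'$ and $\bb(c)=\bb(c')$, then $c$ and $c'$
lie in the same left cell. The same holds for right cells.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\la$ be the two-sided cell of $c$ and put $b=b(A_\la)$. All computations
below take place in $A_\la$.

By Lemma~\ref{lrep}, the image of $K_n$ in $A_\la$ is zero for $n<b$ and
non-zero for $n=b$. Hence $\bb(d)\geq b$ for all $d\geq\la$, and the set
\[
U=\{d\geq\la\mid\kappa_{d,b}\neq0\}
\]
is not empty. For $d\geq\la$ the polynomial $\kappa_{d,b}$ is either zero or
equal to $\ok_d$, so it is non-negative on $C\times C$. We have
\[
\theta_sK_b(x,y)=K_b(x,y)+K_b(sx,y),\qquad
K_b(x,y)\theta_s=K_b(x,y)+K_b(x,sy).
\]
As in the proof of Lemma~\ref{lsupp}, these equalities show the following: if
$d\in U$, and $d'\geq\la$ occurs in $\theta_sd$ or in $d\theta_s$, then
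$d'\in U$. Therefore $\la\subset U$, that is, $\bb=b$ on $\la$.

Let $\Gamma\subset\la$ be a left cell. The module $M_\Gamma$ is a subquotient
of $I_\la$, so the identity element of $I_\la$ acts on it as the identity.
Hence some $d\in\la$ acts on $M_\Gamma$ by a non-zero matrix. All elements of
$\B$ act by non-negative matrices, and $\kappa_{d,b}\neq0$. It follows that
$K_b$ acts on $M_\Gamma$ non-trivially, so $b(M_\Gamma)\leq b$. The opposite
inequality holds because $M_\Gamma$ is a subquotient of $A_\la$. This proves
\eqref{tmain.1}.

In the situation of \eqref{tmain.3}, the left cells of $c$ and $c'$ are
comparable cells of $A_\la$. By \eqref{tmain.1}, applied to $c$ and to $c'$,
both cell modules have $b$-invariant $b$. So the two cells coincide by
Proposition~\ref{pincomp}. The claim for right cells follows by passing to
$\B^*$.

It remains to prove \eqref{tmain.2}. We already know that $\bb(c')\geq b$.
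There are products $\pi,\pi'$ of elements $\theta_s$ such that $c$ occurs in
$\pi c'\pi'$. Since $I_\la$ has an identity element, there is $d\in\la$ with
$dc\neq0$. The structure constants are non-negative, so $d\pi c'\pi'\neq0$.
Hence $d\pi c'$ is a non-zero element of $I_\la$. Let $c''\in\la$ occur in it.
Then $c''\leq_Lc'$, and these two elements lie in different left cells. By
\eqref{tmain.3} we get $\bb(c')\neq\bb(c'')=b$. This completes the proof.
\end{proof}

\subsection{Joseph polynomials}

\begin{theorem}\label{tjoseph}
Let $\la$ be a two-sided cell and let $b$ be the value of $\bb$ on $\la$.
\begin{enumerate}[(i)]
\item\label{tjoseph.1} To the right cells $R\subset\la$ and the left cells
$\Gamma\subset\la$ one can attach homogeneous harmonic polynomials $p_R$ and
$q_\Gamma$ of degree $b$, strictly positive on $C$, such that
\[
\ok_c(x,y)=n_c\,p_R(x)\,q_\Gamma(y),\qquad n_c>0,
\]
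for all $c\in R\cap\Gamma$.
\item\label{tjoseph.2} All left cells in $\la$ have isomorphic special
constituents. Denote this module by $E_\la$. Different two-sided cells give
non-isomorphic modules.
\item\label{tjoseph.3} The polynomials $q_\Gamma$, $\Gamma\subset\la$, form a
basis of a submodule of $\R[V]$ isomorphic to $E_\la$.
\end{enumerate}
In particular, for any fixed $x\in C$, two elements $c,c'\in\B$ lie in the same
left cell if and only if $\ok_c(x,-)$ and $\ok_{c'}(x,-)$ are proportional.
\end{theorem}

\begin{proof}
We again work in $A_\la$. By Theorem~\ref{tmain}\eqref{tmain.2}, the element
$K_b(x,y)$ lies in $I_\la$. By Theorem~\ref{tmain}\eqref{tmain.3}, each left
cell in $\la$ spans a left ideal, so $I_\la=\bigoplus_\Gamma M_\Gamma$. Let
$P_\Gamma$ be the positive generator of $\Cov_b(M_\Gamma)$ from
Theorem~\ref{tcell}. For fixed $y$, the component of $K_b(-,y)$ in $M_\Gamma$
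is a covariant of degree $b$. Hence
\begin{equation}\label{efactor}
K_b(x,y)=\sum_{\Gamma\subset\la}q_\Gamma(y)\,P_\Gamma(x)
\end{equation}
for certain polynomials $q_\Gamma$. This says that
$\ok_c(x,y)=P_{\Gamma,c}(x)q_\Gamma(y)$ for $c\in\Gamma$, where the coordinate
$P_{\Gamma,c}$ is harmonic and positive on $C$. The same argument for $\B^*$
gives $\ok_c(x,y)=p_R(x)Q_{R,c}(y)$ for $c\in R$, where $Q_{R,c}$ is harmonic
and positive on $C$. As $\ok_c$ is non-zero and non-negative on $C\times C$, we
see that $p_R$ is a positive multiple of $P_{\Gamma,c}$, and that $q_\Gamma$ is
a positive multiple of $Q_{R,c}$. This proves \eqref{tjoseph.1}.

Let $E_\Gamma\subset M_\Gamma$ be the special constituent. The coordinates of
$P_\Gamma$ span a submodule of $\R[V]$ isomorphic to
$E_\Gamma^*\cong E_\Gamma$. If $R$ meets $\Gamma$, then this submodule is
generated by $p_R$. So two left cells which meet the same right cell have
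isomorphic special constituents. Any two elements of $\la$ are joined by a
chain in $\la$ whose steps are relations $\leq_L$ or $\leq_R$. By
Theorem~\ref{tmain}\eqref{tmain.3}, each step stays in one left cell or in one
right cell. This proves the first claim of \eqref{tjoseph.2}. The semisimple
algebra $A$ has a filtration by two-sided ideals whose subquotients are the
$I_\la$. Each simple module therefore occurs in exactly one $I_\la$, which
gives the second claim.

Put $E=E_\la$ and let $r$ be the number of left cells in $\la$. The
$E$-isotypic component of $I_\la$ is $J=\bigoplus_\Gamma E_\Gamma$. It is a
simple two-sided ideal of $A_\la$. As $\End_A(E)=\R$, it is isomorphic to
$\End_\R(E)$, and so $r=\dim E$. Since $\Cov_b(E)$ is one-dimensional, we can
choose isomorphisms $E_\Gamma\cong E$ which take all $P_\Gamma$ to the same
covariant $P$. Then $J=E\otimes\R^r$, and \eqref{efactor} becomes
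\[
K_b(x,y)=P(x)\otimes\big(q_\Gamma(y)\big)_\Gamma .
\]
By \eqref{eequiv}, the elements $K_b(x,y)$ span a non-zero two-sided ideal,
which must be $J$. Hence the vectors $(q_\Gamma(y))_\Gamma$ span $\R^r$. This
means that the $q_\Gamma$ are linearly independent.

Their span is also the span of the functions $y\mapsto\varphi(K_b(x,y))$, where
$x\in V$ and $\varphi\in J^*$. By the second equality in \eqref{eequiv}, this
span is an $E$-isotypic submodule of $\R[V]$. Its dimension is $r=\dim E$,
which proves \eqref{tjoseph.3}. The last assertion follows from
\eqref{tjoseph.1}--\eqref{tjoseph.3}.
\end{proof}

We call the modules $E_\la$ \emph{special for $\B$}, and write $E_c=E_\la$ for
$c\in\la$.

\subsection{Change of basis}

\begin{proposition}\label{pchange}
Let $\B$ and $\B'$ be positive bases. Assume that each $d\in\B'$ has the form
$d=\sum_{c\in\B}m_{cd}\,c$ with $m_{cd}\geq0$. Mark the invariants of $\B'$ by
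a prime. Then for every $c\in\B$ we have
\[
\bb(c)=\min\{\bb'(d)\mid m_{cd}>0\},
\]
and $E'_d\cong E_c$ for each $d$ at which this minimum is attained. In
particular, every module which is special for $\B$ is special for $\B'$.
\end{proposition}

\begin{proof}
Comparing the two expansions of $K$, we get
$\kappa_c=\sum_dm_{cd}\,\kappa'_d$. The leading terms of the $\kappa'_d$ are
positive on $C\times C$, so they cannot cancel. This gives the formula for
$\bb(c)$. It also gives $\ok_c=\sum_dm_{cd}\,\ok'_d$, where $d$ now runs over
the elements at which the minimum is attained.

Fix $x\in C$. By Theorem~\ref{tjoseph}, the polynomial $\ok'_d(x,-)$ lies in
the $E'_d$-isotypic component of $\R[V]$, and $\ok_c(x,-)$ lies in the
$E_c$-isotypic component. So the sum of the terms with $E'_d\not\cong E_c$ is
zero. Each such term is positive on $C$, hence there are none.
\end{proof}

\section{Applications}\label{s6}

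\subsection{The Kazhdan-Lusztig basis}

Let $c_w=\sum_{z\leq w}P_{z,w}(1)\,z$, where the $P_{z,w}$ are the
Kazhdan-Lusztig polynomials and $\leq$ is the Bruhat order. By \cite{EW1} this
is a positive basis for every finite Coxeter group. The inversion formula
\cite[Theorem~3.1]{KL} and Theorem~\ref{tpos} give
\[
\kappa_{c_w}(x,y)=\sum_{z\geq w}(-1)^{\ell(z)-\ell(w)}
P_{w_0z,w_0w}(1)\,e^{(x,zy)}\geq0,\qquad x,y\in\oC .
\]
For symmetric groups these functions are the Kazhdan-Lusztig immanants of
\cite{RS}, evaluated at $(e^{x_iy_j})$.

If $W$ is a Weyl group, then the constituents of a two-sided cell module form
a family. The unique member of a family with minimal $b$-invariant is Lusztig's
special representation, and its $b$-invariant is the $a$-invariant of the
family (\cite[Chapters~4 and~5]{Lu1}). In our normalization $c_{w_0}$ spans the
trivial module, so this $a$-invariant is $\ba(w_0w)$ for the cell of $w$.
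Theorem~\ref{tmain}\eqref{tmain.1} thus gives $\bb(c_w)=\ba(w_0w)$, and our
special modules are the usual ones.

\subsection{The $p$-canonical basis}

Let $W$ be the Weyl group of a root datum and let $p$ be any prime. Denote by
${}^pc_w\in A$ the specialization at $q=1$ of the $p$-canonical basis element.
We need the following facts (see \cite[Section~4]{JW}):
\begin{itemize}
\item the structure constants are non-negative, ${}^pc_1=1$ and
${}^pc_s=\theta_s$;
\item if $w=s_1\cdots s_r$ is reduced, then ${}^pc_w$ occurs in
$\theta_{s_1}\cdots\theta_{s_r}$;
\item ${}^pc_w=\sum_z{}^pm_{z,w}\,c_z$ with ${}^pm_{z,w}\geq0$ and
${}^pm_{w,w}=1$.
\end{itemize}
So this is a positive basis. Before specialization the structure constants are
Laurent polynomials with non-negative coefficients. Hence its cells are the
$p$-cells of \cite{Je1}. We put ${}^p\bb(w)=\bb({}^pc_w)$.

\begin{corollary}\label{cp}
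\begin{enumerate}[(i)]
\item\label{cp.1} The function ${}^p\bb$ is constant on two-sided $p$-cells and
strictly monotone along their partial order.
\item\label{cp.2} The module of the left $p$-cell of $w$ has a unique
constituent of minimal $b$-invariant. It occurs once, and its $b$-invariant is
${}^p\bb(w)$.
\item\label{cp.3} The left $p$-cells are classified by the polynomials
$q_\Gamma$, taken up to scalars.
\item\label{cp.4} For each $z\in W$ we have
\[
\ba(w_0z)=\min\{{}^p\bb(w)\mid{}^pm_{z,w}>0\}.
\]
In particular, ${}^p\bb(w)\geq\ba(w_0w)$.
\item\label{cp.5} Each of Lusztig's special representations is the special
module of exactly one two-sided $p$-cell. This defines an injection from
two-sided Kazhdan-Lusztig cells to two-sided $p$-cells, which preserves the
number of left cells.
\end{enumerate}
\end{corollary}

\begin{proof}
The claims \eqref{cp.1}--\eqref{cp.3} follow from Theorems~\ref{tcell},
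\ref{tmain} and~\ref{tjoseph}. The claim \eqref{cp.4} and the existence part of
\eqref{cp.5} are Proposition~\ref{pchange}. Uniqueness and injectivity follow
from Theorem~\ref{tjoseph}\eqref{tjoseph.2}. By
Theorem~\ref{tjoseph}\eqref{tjoseph.3}, the number of left cells on either side
is the dimension of the special module.
\end{proof}

The example of type $B_2$ in the introduction shows that the injection in
\eqref{cp.5} need not be onto. The claims \eqref{cp.1}--\eqref{cp.3} use only
(B1)--(B3). They therefore also hold for the basis of indecomposable objects in
any Hecke category of a finite Coxeter group to which the categorification
theorem of \cite{EW2} applies, including the non-crystallographic types.

\subsection{$W$-graphs with non-negative weights}

A $W$-graph with vertices $i$, sets $\tau(i)\subset S$ and edge weights
$\mu_{ij}$ defines a module in which
\[
\theta_sm_j=
\begin{cases}
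0,&\text{if }s\in\tau(j),\\
2m_j+\sum_{i:\,s\in\tau(i)}\mu_{ij}\,m_i,&\text{if }s\notin\tau(j).
\end{cases}
\]
If the weights are non-negative, this is a positive module. This is the case
for the admissible $W$-graphs of \cite{St2}, whether or not they come from a
Kazhdan-Lusztig cell.

\begin{corollary}
Let $\chi$ be the character of a $W$-graph with non-negative real edge weights.
Then
\[
\sum_{w\in W}\chi(w)\,e^{(x,wy)}\geq0\qquad\text{for all }x,y\in\oC .
\]
If the graph consists of a single cell, then $\chi$ has a unique irreducible
constituent of minimal $b$-invariant, and this constituent has multiplicity
one.
\end{corollary}

\begin{proof}
The sum is the trace of the matrix of $K(x,y)$, whose entries are non-negative
by Theorem~\ref{tpos}. The second claim is
Theorem~\ref{tcell}\eqref{tcell.2}.
\end{proof}

\end{document}
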